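\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\newenvironment{pf}{\par\noindent\underline{Proof}\quad}{$\;\diamond$\par\medskip}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bib}[1]{\par\medskip\noindent{\bf [#1]}\ \ }

\begin{document}

\title{\bf Trapped Surfaces and Timelike Incompleteness in General Relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the hypotheses of Penrose's singularity theorem, with nothing added, imply the existence of incomplete \emph{timelike} geodesics. The trapped surface is perturbed at random, and the null energy condition is shown to spread the momentum of the light rays it emits. This bounds the proper time of every particle which stays in a certain region. We deduce also an area law for the horizon of an eternal observer. An example shows that the incomplete geodesics can form a Liouville-null set, and that relativistic diffusions need not explode.
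\end{abstract}

\tableofcontents

\section{Introduction}\label{sec.I}

Penrose's theorem [P] states that a globally hyperbolic space-time with a non-compact Cauchy surface, which satisfies the null energy condition and contains a closed trapped surface, has an incomplete light ray. It says nothing about massive particles, since null and timelike completeness are in general independent properties ([B-E-E], Chapter 6). This is a real gap, stressed again by Kerr [K]: proper time is what an observer measures, and the affine parameter of a light ray is not. The later theorems do not fill it (see the review [S-G]). Those of Hawking and Penrose [H-P] and of Galloway and Senovilla [G-S] give an incomplete causal geodesic, which may be null. Hawking's theorem ([H-E], Section 8.2) gives a timelike one, but requires the strong energy condition and the contraction of a whole spacelike hypersurface. To our knowledge, whether a trapped surface forces timelike incompleteness has remained open, even in vacuum. In this article we show that it does.

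Our argument bears a resemblance to the idea of Franchi and Le Jan [F-LJ2], who built on [Du] and [F-LJ1]. They replace the single geodesic by a random motion, in which curvature satisfying an energy condition acts by spreading the velocity over the hyperbolic fibres of the unit tangent bundle. Here the noise is in the initial surface instead of along the path. A random perturbation of the trapped surface sends to a given point a light ray with random momentum. The null energy condition bounds the density of this momentum, in terms of the exit law of the hyperbolic Brownian motion which drives the diffusions of [F-LJ2]. Although each momentum is null, their mean is then timelike, uniformly, and this makes it possible to measure proper time with light rays.

We assume only global hyperbolicity and the null energy condition, in any dimension $\ge 3$, and obtain the following.

\smallskip\noindent
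- Let $T$ be a piece of surface with a negative null expansion at one point. A particle which starts at parameter distance $\delta$ before this point, on the other null normal, cannot live longer than $C\sqrt\delta$ outside the chronological future of $T$ (Theorem \ref{the.bound}).

\smallskip\noindent
- Under \underline{Penrose's hypotheses}, the space-time is \underline{future timelike geodesically incomplete}. An incomplete timelike geodesic starts from almost every point of some non-empty open set. The same holds for outer trapped surfaces (Theorem \ref{the.ray} and Corollary \ref{cor.Penrose}).

\smallskip\noindent
- The horizon of an observer having infinite lifetime has non-negative expansion (Corollary \ref{cor.area}). The area theorems of [H-E] and [C-D-G-H] assume that the generators are complete, or that there is a regular conformal infinity. Neither is needed here.

\smallskip\noindent
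- One cannot replace ``almost every point'' by a set of initial velocities of positive Liouville measure. Nor can one replace geodesics by the basic relativistic diffusion or the $R$-diffusion of [F-LJ2] (Proposition \ref{pro.ex}). So Penrose's theorem has no direct analogue for these diffusions, whose explosion was studied in [B] and [B-F].

\smallskip
Three ingredients are borrowed. Sliding paraboloids and measuring the contact set is the Alexandrov-Bakelman-Pucci method, see [C-C], and [Ca] for manifolds. The Wronskian identity of Section \ref{sec.spread} is a form of Etherington's reciprocity law [Et]. Bounding proper time by a function with uniformly timelike gradient is the usual role of steep time functions [M-S].

Section \ref{sec.prel} gathers the notation. The main estimate is proved in Section \ref{sec.random}, and its consequences in Section \ref{sec.inc}. These two sections use no stochastic differential equation. The diffusions themselves appear in the example of Section \ref{sec.ex}.

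\section{Causal curves and curvature}\label{sec.prel}

\subsection{Standing assumptions}\label{sec.ass}

Let $(\M,g)$ be a smooth, connected, time-oriented Lorentz manifold of dimension $m+2\ge3$. The signature is $(-,+,\ldots,+)$, opposite to that of [F-LJ2]. We assume throughout that $\M$ is \underline{globally hyperbolic} and satisfies the \underline{null energy condition}:
\[
\Ric(k,k)\ge0\quad\hbox{for every null vector }k.
\]
We denote by $I^\pm$ and $J^\pm$ the chronological and causal futures and pasts, by $\tau$ the time separation, and by $T^1\M$ the bundle of future unit timelike vectors. Causal curves are future-directed. A \underline{surface} is a smooth spacelike submanifold of dimension $m$, without boundary, not necessarily closed.

We use the following classical facts ([O], Chapter 14, and [B-E-E]). The function $\tau$ is finite and continuous. If $q\in I^+(p)$, some timelike geodesic from $p$ to $q$ has length $\tau(p,q)$. The sets $J^\pm(K)$ are closed for compact $K$. Every point has arbitrarily small causally convex neighbourhoods. A future-inextendible causal curve eventually leaves any compact set for good. We also use the following ([O], Proposition 10.46 and Theorem 10.51).

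\begin{lem}\label{lem.ON}
$(i)$ If a causal curve from $p$ to $q$ is not an unbroken null pregeodesic, then $q\in I^+(p)$.

\noindent $(ii)$ Let $\Sigma$ be a spacelike submanifold and $q\notin I^+(\Sigma)$. Any causal curve from $\Sigma$ to $q$ is, up to parametrization, a null geodesic normal to $\Sigma$, with no focal point of $\Sigma$ before $q$.
\end{lem}

\subsection{Focusing of light rays}\label{sec.foc}

Let $\ell$ be a future null normal field along a surface $\Sigma$. The bilinear form $(e,e')\mapsto g(\nabla_e\ell,e')$ on $T_x\Sigma$ is symmetric. Its trace $\theta$ is the \underline{expansion} of $\Sigma$ in the direction $\ell$.

Set $\gamma(t)=\exp_x(t\ell)$. Given a basis $(e_1,\ldots,e_m)$ of $T_x\Sigma$, let $A_i$ be the Jacobi field along $\gamma$ such that
\begin{equation}\label{f.A}
A_i(0)=e_i\,,\qquad A_i'(0)=\nabla_{e_i}\ell\,.
\end{equation}
Both $A_i$ and $A_i'$ are orthogonal to $\dot\gamma$. Set ${\cal A}(t)=\sqrt{\det g(A_i(t),A_j(t))}$.

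\begin{lem}\label{lem.area}
If $\theta\le0$ at $x$, and if $\Sigma$ has no focal point along $\gamma$ on $]0,\lambda[$, then ${\cal A}(\lambda)\le{\cal A}(0)$.
\end{lem}
\begin{pf}
On $[0,\lambda[$ we have ${\cal A}>0$, and $(\log{\cal A})'(0)=\theta\le0$. Raychaudhuri's equation gives $(\log{\cal A})''\le-\Ric(\dot\gamma,\dot\gamma)\le0$. Hence ${\cal A}$ is non-increasing, and we conclude by continuity at $\lambda$.
\end{pf}

\subsection{Vertical diffusions}\label{sec.vert}

Each fibre $T^1_q\M$ is a hyperbolic space of dimension $m+1$. We denote its gradient and Laplacian by $\nabla^v$ and $\Delta^v$. Given $v\in T^1_q\M$, let $\Sp_v$ be the unit sphere of $v^\perp$. Any future null vector at $q$ can be written uniquely as
\begin{equation}\label{f.sky}
k=\omega\,(v+\xi)\,,\qquad \xi\in\Sp_v\,,\quad \omega=-g(k,v)>0\,.
\end{equation}
Thus $\Sp_v$ is the boundary at infinity of the fibre, and $\omega$ is the \underline{energy} of $k$ measured by $v$. The uniform probability on $\Sp_v$ is the exit law of the Brownian motion of the fibre started from $v$.

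Let $\LL^0$ generate the geodesic flow on $T^1\M$. For a smooth function $\Xi\ge0$ on $\M$, the \underline{$\Xi$-diffusion} of [F-LJ2] is the process on $T^1\M$ with generator
\begin{equation}\label{f.gen}
\LL^0+{\textstyle\frac12}\,\Xi\,\Delta^v ,
\end{equation}
defined up to the time at which it leaves all compact sets. The choice $\Xi=0$ gives the geodesic flow, and a positive constant gives the basic relativistic diffusion. A positive multiple of the scalar curvature, when the latter is non-negative in our signature, gives the $R$-diffusion.

\section{Light rays issued from a random surface}\label{sec.random}

In this section we fix a surface $T$, a point $y_0\in T$, and future null normal fields $\ell,\underline\ell$ along $T$ near $y_0$, with $g(\ell,\underline\ell)=-1$. We assume only that
\begin{equation}\label{f.hyp}
\hbox{the expansion of $T$ in the direction $\ell$ is negative at $y_0$.}
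\end{equation}
For small $\delta>0$ we set $\,p_\delta=\exp_{y_0}(-\delta\,\underline\ell)$.

\subsection{Construction of the random surface}\label{sec.constr}

Take coordinates $y\in\R^m$ on $T$, centred and orthonormal at $y_0$. For small $r>0$, the points $\exp_y(h\,\underline\ell)$ with $|y|<r$ and $|h|<r$ form an embedded null hypersurface $\NN$, with coordinates $(y,h)$. Its null direction is $\p_h$, so that $g$ restricts on it to $g_{ij}(y,h)\,dy^idy^j$. We may assume that $\det(g_{ij})\le4$, and that
\begin{equation}\label{f.achr}
\hbox{any causal curve joining two distinct points of $\NN$ runs along a generator.}
\end{equation}
To see the latter, foliate by surfaces a small spacelike hypersurface containing $T$ near $y_0$, with $T$ as a leaf, and shoot the null normals on the side of $\underline\ell$. This gives a smooth function $w$ with past null gradient on a causally convex neighbourhood of $y_0$. For small $r$, $\NN$ lies in a level set of $w$. A causal curve between two points of $\NN$ stays in the neighbourhood, and $w$ is non-decreasing along it. So $w$ is constant along it, and its velocity is collinear with $\nabla w$.

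For $\mu>0$ and $z\in\R^m$, define on $\NN$
\[
u_z(y,h)=h-{\textstyle\frac\mu2}\,|y-z|^2 .
\]
The level sets of $u_z$ are graphs over $y$, hence surfaces. At $x\in\NN$ their two null normal directions are $\p_h$ and $\ell_z(x)$, where $\ell_z(x)$ is the unique null vector such that
\begin{equation}\label{f.lz}
g(\ell_z,\cdot)=-du_z=-dh+\mu\,(y-z)\cdot dy\qquad\hbox{on }T_x\NN .
\end{equation}
It is future-directed and smooth in $(x,z)$. The expansion of such a graph in the direction $\ell_z$ depends continuously on its $2$-jet. By (\ref{f.hyp}), we can therefore fix $\mu$ and $r$ so small that
\begin{equation}\label{f.neg}
\hbox{for $|z|<r$, all level sets of $u_z$ have negative expansion in the direction $\ell_z$.}
\end{equation}

Now take $\rho>0$ such that $3\rho<r$ and $2\mu\rho^2<r$, and set
\[
\delta={\textstyle\frac12}\mu\rho^2,\qquad Q=\big\{|y|\le3\rho\,,\ |h|\le2\mu\rho^2\big\}\subset\NN,\qquad W=I^+(p_\delta)\setminus J^+(T)\,.
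\]
For $q\in W$ and $|z|<\rho$, define
\begin{equation}\label{f.Phi}
\Phi_z(q)=\max\big\{u_z(x)\ \big|\ x\in Q\cap J^-(q)\big\}.
\end{equation}
The set in (\ref{f.Phi}) is compact and contains $p_\delta=(0,-\delta)$. The function $\Phi_z(q)$ is continuous in $z$, and non-decreasing along causal curves of $W$. Finally, let $Z$ be a random point, uniform in the ball $\{|z|<\rho\}$. The last level set of $u_Z$ which is visible from $q$ is our \underline{random surface}.

\begin{lem}\label{lem.contact}
Let $q\in W$ and $|z|<\rho$. Then $-\mu\rho^2<\Phi_z(q)<0$. Any point $x$ achieving the maximum in (\ref{f.Phi}) is interior to $Q$. It is joined to $q$ by the null geodesic $\gamma(t)=\exp_x(t\ell_z)$, $0\le t\le\lambda$, and the level set of $u_z$ through $x$ has no focal point along $\gamma$ before $q$.
\end{lem}
We call such a geodesic a \underline{contact ray} for $(q,z)$, and $k=\dot\gamma(\lambda)$ its \underline{momentum}.
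\begin{pf}
Points of $\NN$ with $h\ge0$ belong to $J^+(T)$. Hence $h<0$ on $Q\cap J^-(q)$, and $\Phi_z(q)<0$. On the other hand $u_z(p_\delta)>-\mu\rho^2$. At a maximum point we thus have $-\mu\rho^2<h<0$ and $|y-z|^2<2\rho^2$, so this point is interior to $Q$.

Let $\Sigma$ be the level set of $u_z$ through $x$, in the interior of $Q$. If $q$ were in $I^+(x')$ for some $x'\in\Sigma$, we could increase the coordinate $h$ of $x'$ slightly and remain in $J^-(q)$. This would contradict maximality, so $q\notin I^+(\Sigma)$. Moreover $q\notin\NN$, by (\ref{f.achr}) and since $q\in I^+(p_\delta)$. By Lemma \ref{lem.ON}, $x$ is joined to $q$ by a null geodesic normal to $\Sigma$, with no focal point before $q$. Its initial direction is not $\p_h$, since it would then pass through points of $Q\cap J^-(q)$ having a larger $u_z$. So it is $\ell_z$.
\end{pf}

\subsection{Spreading of the momentum}\label{sec.spread}

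This is the only place where curvature is used. We show that no observer, however fast, sees most of the contact rays with low energy. Set $C_m=2\,|\Sp^m|/|\mathbb B^m|$, where $\Sp^m$ is the unit $m$-sphere and $\mathbb B^m$ is the unit ball of $\R^m$.

\begin{prop}\label{pro.spread}
Let $q\in W$, $v\in T^1_q\M$ and $\sigma>0$. Outside an event of probability at most
\[
C_m\,\Big(\frac{\sigma}{\mu\rho}\Big)^{m},
\]
every contact ray for $(q,Z)$ has energy $-g(k,v)>\sigma$.
\end{prop}
\begin{pf}
$(i)$ We first recover $z$ from the direction of arrival. Let ${\cal O}\subset\Sp_v$ be the set of $\xi$ such that the null geodesic arriving at $q$ with direction $v+\xi$ has previously crossed $\NN$ transversally. By (\ref{f.achr}), it meets $\NN$ at a single point $x(\xi)$. By the implicit function theorem, ${\cal O}$ is open and $x(\xi)$ is smooth.

Parametrize this geodesic $\gamma_\xi$ affinely, so that $\gamma_\xi(0)=x(\xi)$ and $g(\dot\gamma_\xi(0),\p_h)=-1$. By (\ref{f.lz}) there is a unique $z(\xi)\in\R^m$ such that $\dot\gamma_\xi(0)=\ell_{z(\xi)}(x(\xi))$. Define $\lambda(\xi)$ and $\omega(\xi)$ by
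\begin{equation}\label{f.end}
\gamma_\xi(\lambda(\xi))=q\,,\qquad \dot\gamma_\xi(\lambda(\xi))=\omega(\xi)\,(v+\xi)\,.
\end{equation}
The maps $z,\lambda,\omega$ are smooth on ${\cal O}$. Any contact ray for $(q,z)$ is $\gamma_\xi$ for some $\xi\in{\cal O}$ such that $z(\xi)=z$.

$(ii)$ Fix $\xi$ such that $\gamma=\gamma_\xi$ is a contact ray. We claim that the Jacobian of $z(\cdot)$ at $\xi$ satisfies
\begin{equation}\label{f.jac}
|\det dz(\xi)|\le2\,\big(\omega(\xi)/\mu\big)^m .
\end{equation}
Let $\Sigma$ be the level set of $u_z$ through $x=x(\xi)$. Let $(e_i)$ be the basis of $T_x\Sigma$ dual to $(dy^i)$, and let $A_i$ be the Jacobi fields (\ref{f.A}) for the normal $\ell_z$.

Move $\xi$ in a direction $\eta\in T_\xi\Sp_v$, and denote by $D$ the derivative in this direction. The variation field $J$ of $\gamma_\xi$ is a Jacobi field. Differentiating (\ref{f.end}) and using the geodesic equation gives
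\begin{equation}\label{f.Jend}
J(\lambda)=-(D\lambda)\,\dot\gamma(\lambda)\,,\qquad J'(\lambda)=\frac{D\omega}{\omega}\,\dot\gamma(\lambda)+\omega\,\eta\,.
\end{equation}
Since all the geodesics are null, $g(J,\dot\gamma)$ is constant, and it vanishes by (\ref{f.Jend}). Hence $J(0)=Dx$, which is tangent to $\NN$ and orthogonal to $\ell_z$, is tangent to $\Sigma$. Moreover
\[
J'(0)=\nabla_{Dx}\,\ell_z+\sum_j(Dz^j)\,\frac{\p\ell_z}{\p z^j}\,.
\]
The Wronskian $g(J',A_i)-g(J,A_i')$ is constant along $\gamma$. At $t=0$, the terms $g(\nabla_{Dx}\ell_z,e_i)$ and $g(Dx,\nabla_{e_i}\ell_z)$ cancel by symmetry, and what remains equals $-\mu\,Dz^i$ by (\ref{f.lz}). At $t=\lambda$ it equals $\omega\,g(\eta,A_i(\lambda))$, by (\ref{f.Jend}) and because $A_i$ and $A_i'$ are orthogonal to $\dot\gamma$. Therefore
\begin{equation}\label{f.recip}
Dz^i=-\frac\omega\mu\;g\big(\eta,A_i(\lambda)\big)\,,\qquad 1\le i\le m\,.
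\end{equation}
Now $\dot\gamma(\lambda)^\perp$ is the orthogonal sum of the null line $\R\,\dot\gamma(\lambda)$ and of $T_\xi\Sp_v$. So the $A_i(\lambda)$ have the same Gram matrix as their components in $T_\xi\Sp_v$, and (\ref{f.recip}) gives
\[
|\det dz(\xi)|=(\omega/\mu)^m\,{\cal A}(\lambda)\,.
\]
By (\ref{f.neg}) and Lemma \ref{lem.contact}, Lemma \ref{lem.area} applies. It yields ${\cal A}(\lambda)\le{\cal A}(0)=\sqrt{\det(g_{ij})}\le2$, which proves (\ref{f.jac}).

$(iii)$ By $(i)$ and $(ii)$, any $z$ having a contact ray of energy at most $\sigma$ lies in the image, under $z(\cdot)$, of the $\sigma$-compact set
\[
\big\{\xi\in{\cal O}\ \big|\ |\det dz(\xi)|\le2(\sigma/\mu)^m\big\}.
\]
By the area formula, this image has measure at most $2\,|\Sp^m|\,(\sigma/\mu)^m$. It remains to divide by $|\mathbb B^m|\,\rho^m$.
\end{pf}

\begin{rem}\rm
Formula (\ref{f.jac}) says that the law of the direction of arrival is dominated by a constant times $\omega^m$ times the exit law of the vertical Brownian motion started from $v$. This product does not depend on $v$, since the Poisson kernel of the fibre is proportional to $\omega^{-m}$. No information on the length of the rays, or on the curvature they meet, is needed beyond the sign of $\Ric(k,k)$.
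\end{rem}

\subsection{A bound on proper time}\label{sec.bound}

The energy of a contact ray bounds from below the rate at which the observer sees the surface advance.

\begin{lem}\label{lem.growth}
Let $c$ be a smooth timelike curve in $W$, and let $k$ be the momentum of a contact ray for $(c(s),z)$. Then
\[
\liminf_{\e\searrow0}\ \frac{\Phi_z(c(s+\e))-\Phi_z(c(s))}{\e}\ \ge\ -g(k,\dot c(s))\,.
\]
\end{lem}
\begin{pf}
Let $\gamma:[0,\lambda]\to\M$ be the ray and $(y,h)$ its origin. Set $\omega=-g(k,\dot c(s))$, and take $0<a<\omega$. Let $V_0$ and $V_1$ be the parallel fields along $\gamma$ such that $V_0(0)=a\,\p_h$ and $V_1(\lambda)=\dot c(s)$. Set
\[
V(t)=(1-t/\lambda)\,V_0(t)+(t/\lambda)\,V_1(t)\,.
\]
Choose a smooth variation $\gamma_\e$ of $\gamma$, with variation field $V$, which runs from $(y,h+a\e)$ to $c(s+\e)$. Since $g(V_0,\dot\gamma)=-a$ and $g(V_1,\dot\gamma)=-\omega$, we have on all of $[0,\lambda]$
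\[
\frac{\p}{\p\e}\Big|_{\e=0}\,g(\dot\gamma_\e,\dot\gamma_\e)=2\,g(V',\dot\gamma)=\frac{2\,(a-\omega)}{\lambda}<0\,.
\]
So for small $\e>0$ the curve $\gamma_\e$ is timelike, and its origin lies in $Q$. This gives $\Phi_z(c(s+\e))\ge\Phi_z(c(s))+a\e$. We conclude by letting $a\nearrow\omega$.
\end{pf}

\begin{theo}\label{the.bound}
Assume (\ref{f.hyp}). There is a constant $C$ such that, for all small enough $\delta>0$,
\[
\tau(p_\delta,q)\le C\sqrt\delta\qquad\hbox{for every }q\in\M\setminus I^+(T)\,.
\]
\end{theo}
\begin{pf}
We may suppose that $q\in I^+(p_\delta)$. Let $c:[0,\tau_0]\to\M$ be a unit speed geodesic from $p_\delta$ to $q$, of length $\tau_0=\tau(p_\delta,q)$. For $0<s<\tau_0$ we have $c(s)\in W$, since $c(s)\in J^+(T)$ would imply $q\in I^+(T)$. The function
\[
\Psi(s)=\mathbb E\big[\Phi_Z(c(s))\big],\qquad 0<s<\tau_0\,,
\]
is non-decreasing, and takes its values in $[-\mu\rho^2,0]$ by Lemma \ref{lem.contact}.

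Set $\sigma=\mu\rho\,(2C_m)^{-1/m}$ and fix $s$. Apply Proposition \ref{pro.spread} with $v=\dot c(s)$, and then Lemma \ref{lem.growth}. With probability at least $1/2$, the lower right derivative of $\Phi_Z\circ c$ at $s$ is at least $\sigma$. The difference quotients are non-negative, so by Fatou's lemma the lower right derivative of $\Psi$ is at least $\sigma/2$, at every $s$. As $\Psi$ is monotone, we get $\tau_0\,\sigma/2\le\mu\rho^2$, that is
\[
\tau_0\le2\,(2C_m)^{1/m}\,\rho=2\,(2C_m)^{1/m}\sqrt{2\delta/\mu}\;.
\]
Since $\mu$ does not depend on $\delta$, this is the claim.
\end{pf}

\section{Timelike incompleteness}\label{sec.inc}

\subsection{From a light ray to timelike geodesics}\label{sec.ray}

A bound on proper time is not yet a statement about geodesics, because maximizing timelike geodesics may converge to a null one. We exclude this for almost every starting point.

\begin{theo}\label{the.ray}
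Assume (\ref{f.hyp}), and suppose that the future-inextendible null geodesic $\gamma$ issued from $y_0$ with velocity $\ell$ never meets $I^+(T)$. Then for small $\delta>0$ the open set
\[
U=I^+(p_\delta)\cap I^-(\gamma)
\]
is not empty. From almost every point of $U$ there starts a future-inextendible timelike geodesic of length at most $C\sqrt\delta$.
\end{theo}
\begin{pf}
The null geodesic from $p_\delta$ to $y_0$, followed by $\gamma$, has a corner. By Lemma \ref{lem.ON}, all points of $\gamma$ after $y_0$ lie in $I^+(p_\delta)$, so $U\ne\emptyset$. Let $q_j$ be a sequence of points running to the end of $\gamma$. It leaves every compact set.

Let $c:[0,1]\to U$ be a smooth timelike curve. For large $j$ we have $q_j\in I^+(c(1))$. By Theorem \ref{the.bound} and the reverse triangle inequality, the functions
\[
f_j(s)=\tau(c(s),q_j)
\]
are then decreasing, with values in $]0,C\sqrt\delta\,]$. Hence $\int_0^1|f_j'|\,ds\le C\sqrt\delta$. By Fatou's lemma, for almost every $s\in\,]0,1[$ all these $f_j$ are differentiable at $s$, and $\liminf_j|f_j'(s)|<\infty$. Fix such an $s$, and set $x=c(s)$.

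Let $v_j\in T^1_x\M$ be the initial velocity of a maximizing geodesic from $x$ to $q_j$. Vary this geodesic, keeping $q_j$ fixed and moving its origin along $c$. The first variation formula gives, for $\e$ of either sign,
\[
f_j(s+\e)\ge f_j(s)+\e\,g(\dot c(s),v_j)+o(\e)\,.
\]
Therefore $f_j'(s)=g(\dot c(s),v_j)$. As $\dot c(s)$ is timelike, the function $|g(\dot c(s),\cdot)|$ is proper on $T^1_x\M$. So along a subsequence we have $v_j\to v\in T^1_x\M$ and $f_j(s)\to\tau_*\le C\sqrt\delta$.

If the geodesic with initial velocity $v$ were defined on $[0,\tau_*]$, the points $q_j=\exp_x(f_j(s)\,v_j)$ would converge along this subsequence, which is impossible. So the lifetime of this geodesic is at most $C\sqrt\delta$.

The vectors whose lifetime is at most $C\sqrt\delta$ form a closed subset of $T^1\M$, whose projection on $\M$ is a Borel set. We have shown that this projection contains almost every point of every smooth timelike segment of $U$. We conclude by Fubini's theorem, in flow boxes of a timelike vector field.
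\end{pf}

\subsection{Case of a trapped surface}\label{sec.trapped}

A compact non-empty surface is \underline{trapped} if its expansion is negative at every point, in both future null normal directions.

\begin{cor}\label{cor.Penrose}
Let $\M$ be a globally hyperbolic space-time of dimension at least $3$, which satisfies the null energy condition and has a non-compact Cauchy surface. Suppose that one of the following holds.

\noindent $(i)$ $\M$ contains a trapped surface $T$.

\noindent $(ii)$ Some smooth spacelike Cauchy surface contains a compact domain $K$, whose smooth boundary $T$ has negative expansion in the outgoing null direction.

\noindent Then $\M$ is future timelike geodesically incomplete. More precisely, an incomplete timelike geodesic starts from almost every point of some non-empty open set.
\end{cor}
\begin{pf}
We only need the ray $\gamma$ of Theorem \ref{the.ray}, which comes from Penrose's argument. In case $(i)$, set $K=T$. The set $\p J^+(K)=J^+(K)\setminus I^+(K)$ is a non-empty closed achronal topological hypersurface. The flow of a timelike vector field maps it onto an open subset of the Cauchy surface, which is connected and non-compact. Hence $\p J^+(K)$ is not compact (see [O], proof of Theorem 14.61).

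Take points $q_j\in\p J^+(K)\setminus K$ leaving every compact set. By Lemma \ref{lem.ON}, we have $q_j=\exp(\lambda_j\ell_j)$ for some future null normal $\ell_j$ of $T$, of unit length for an auxiliary Riemannian metric. In case $(ii)$ this normal is outgoing, since all other null geodesics issued from $K$ enter $I^+(K)$ at once. The geodesic segment up to $q_j$ avoids $I^+(K)$.

Along a subsequence, $\ell_j$ converges to a null normal $\ell$ with negative expansion. Let $\gamma$ be the maximal geodesic with initial velocity $\ell$, and let $\lambda\ge0$ belong to its domain. Since $(q_j)$ has no convergent subsequence, we have $\lambda_j>\lambda$ for large $j$. So $\gamma(\lambda)=\lim\exp(\lambda\ell_j)$ lies outside the open set $I^+(K)$, which contains $I^+(T)$. Theorem \ref{the.ray} applies.
\end{pf}

\begin{rem}\rm
In particular, consider a globally hyperbolic development of asymptotically flat data, in vacuum or with matter satisfying the null energy condition. As soon as a trapped surface forms, for instance by the mechanism of [Ch], some freely falling observer has a finite lifetime. No symmetry and no form of cosmic censorship is involved.
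\end{rem}

\subsection{Case of an observer's horizon}\label{sec.hor}

\begin{cor}\label{cor.area}
Let $P$ be the union of the chronological pasts of a family of timelike curves, each of infinite length towards the future. Let $T$ be a surface disjoint from $P$. Let $\gamma$ be a null geodesic segment contained in $\p P$ and issued from a point $y_0\in T$. Then $\gamma$ is normal to $T$, and the expansion of $T$ at $y_0$ in the direction of $\gamma$ is non-negative.

In particular, wherever $\p P$ is a smooth null hypersurface, the area element of its sections is non-decreasing along the generators.
\end{cor}
\begin{pf}
Since $P$ is a past set disjoint from $T$, the open set $I^+(T)$ misses $P$, hence also $\p P$. So $\gamma$ is normal to $T$, by Lemma \ref{lem.ON}.

Suppose that the expansion is negative. As in the proof of Theorem \ref{the.ray}, $I^+(p_\delta)$ contains a point of $\gamma$, and therefore meets $P$. So one curve $c$ of the family eventually enters $I^+(p_\delta)$, and $\tau(p_\delta,c(s))\to\infty$. But $c$ lies in $P$ and never enters $I^+(T)$. This contradicts Theorem \ref{the.bound}. For the last assertion, take for $T$ a section of $\p P$.
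\end{pf}

\section{Example of a warped product}\label{sec.ex}

It is natural to ask whether a trapped surface forces a positive proportion of geodesics, or of diffusion paths, to be incomplete. We show that it does not.

\subsection{The metric}\label{sec.metric}

On $\M=\R^2\times\Sp^2$, with coordinates $(t,x)$ on $\R^2$ and the round metric $d\Omega^2$ on $\Sp^2$, set $F(x)=\cosh^{-2}x$ and
\[
g_0=F\,(-dt^2+dx^2)+{\textstyle\frac19}\,F^2\,d\Omega^2\,,\qquad g=e^{2\e\varphi}\,g_0\,.
\]
Here $\varphi(t,x)$ is smooth, compactly supported, and equal to $-t$ near $(0,0)$. The constant $\e>0$ is small.

\begin{lem}\label{lem.metric}
For small $\e$, $(\M,g)$ is globally hyperbolic with non-compact Cauchy surfaces, satisfies the dominant (hence the null) energy condition, and has positive scalar curvature. The sphere $\{t=x=0\}$ is trapped.
\end{lem}
\begin{pf}
The metric $g$ is conformal to $-dt^2+(dx^2+\frac19F\,d\Omega^2)$, and the Riemannian metric in brackets is complete. So the level sets of $t$ are Cauchy surfaces.

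With $r=\tanh x$, we have $F=1-r^2$ and $g_0=-F\,dt^2+F^{-1}dr^2+b^2\,d\Omega^2$, where $b=F/3$. In the obvious orthonormal frame the Ricci tensor of $g_0$ is diagonal. Denoting $d/dr$ by a prime, and setting $n=1/F\ge1$, its entries are
\[
\Ric_{00}=\frac{F''}2+\frac{F'b'}{b}=4n-5\,,\qquad \Ric_{11}=-\Ric_{00}-\frac{2Fb''}{b}=9-4n\,,
\]
\[
\Ric_{22}=\Ric_{33}=\frac{1-(Fbb')'}{b^2}=9n^2-8n+10\,.
\]
The scalar curvature is $18n^2-24n+34>0$. The Einstein tensor has entries
\[
G_{00}=9n^2-8n+12\,,\qquad G_{11}=4-G_{00}\,,\qquad G_{22}=G_{33}=4n-7\,.
\]
So $G_{00}>|G_{ii}|$ for $i=1,2,3$. These strict conditions persist for $g$ when $\e$ is small, since $\varphi$ has compact support.

Finally, the radius of the spheres for $g$ is $e^{\e\varphi}F/3$. Its logarithmic derivatives along $\p_t\pm\p_x$ at $(0,0)$ both equal $-\e$.
\end{pf}

\subsection{Non-explosion of the $\Xi$-diffusions}\label{sec.nonexp}

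A vector is called \underline{radial} if it has no component along $\Sp^2$. Radial vectors form a Liouville-null subset of $T^1\M$.

\begin{prop}\label{pro.ex}
Let $\Xi\ge0$ be a smooth function on $\M$, bounded on each set $\{|x|\le X\}$. Almost surely, the $\Xi$-diffusion started from a non-radial vector does not explode.

In particular, although Corollary \ref{cor.Penrose} applies to $(\M,g)$, Liouville-almost every timelike geodesic is future complete. The basic relativistic diffusion and the $R$-diffusion, started from almost any vector, have infinite lifetime.
\end{prop}
\begin{pf}
Let $N=e^{\e\varphi}\sqrt F$, a bounded function. For $v\in T^1\M$, denote by $\alpha$ the hyperbolic distance from $v$ to $\p_t/N$. Denote by $\beta\le\alpha$ its distance to the hyperbolic line of radial vectors. The energy and the angular momentum of $v$ are
\[
E=-g(\p_t,v)=N\cosh\alpha\,,\qquad L={\textstyle\frac13}\,e^{\e\varphi}F\,\sinh\beta\,.
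\]
They satisfy
\begin{equation}\label{f.LE}
L/E\le\sqrt F\le1\,.
\end{equation}
By spherical symmetry, $\LL^0L=0$. As $\p_t$ is a conformal Killing field, $\LL^0E=\e\,\p_t\varphi$. Since $E\ge N$ is bounded below on the support of $\varphi$, both $\LL^0(\log E)$ and $\LL^0(1/E)$ are bounded.

In the three-dimensional fibres, we have $\Delta^v\cosh\alpha=3\cosh\alpha$ and $\Delta^vf(\beta)=f''+(\tanh\beta+\coth\beta)f'$. This gives $|\nabla^v\log E|\le1$ and
\begin{equation}\label{f.lapl}
\Delta^v\frac1E=-\frac{1+2\cosh^{-2}\alpha}{E}\,,\qquad \Delta^v\log E=2+\cosh^{-2}\alpha\,,\qquad \Delta^v\log L=2\,.
\end{equation}

Fix $s_1>0$. Let $\zeta$ be the minimum of $s_1$, the explosion time and the first zero of $L_s$. We apply It\^o's formula on $[0,\zeta[$, with the generator (\ref{f.gen}). As in Section 5 of [F-LJ2], we use the fact that a continuous local martingale converges almost surely on the event where it is bounded on one side.

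First, by (\ref{f.lapl}), the non-negative process
\[
\frac1{E_s}+\frac12\int_0^s\frac{\Xi}{E}\,\big(1+2\cosh^{-2}\alpha\big)\,ds'
\]
is the sum of a local martingale and a bounded process. Hence $\int_0^\zeta\Xi\,E^{-1}ds<\infty$. As $\cosh^{-2}\alpha\le N/E$, we get also $\int_0^\zeta\Xi\cosh^{-2}\alpha\;ds<\infty$.

Next, the drift of $\log(L_s/E_s)$ is $-\frac12\,\Xi\cosh^{-2}\alpha-\LL^0(\log E)$, which is therefore integrable on $[0,\zeta[$. By (\ref{f.LE}), the martingale part is bounded above, so it converges. Thus $L_s/E_s$ is bounded away from $0$. By (\ref{f.LE}) again, so is $F(x_s)$, which means that $x_s$ is bounded.

Consequently $\Xi$ is bounded along the path. Then $\log E_s$ has bounded drift and finite quadratic variation, and it converges to a finite limit. It follows that $L_s$ is bounded away from $0$, and that $\alpha_s$, $\dot t_s=E_s/N^2$ and $t_s$ are bounded. So the path stays in a compact set of non-radial vectors up to time $\zeta$. Neither explosion nor a zero of $L$ occurs by time $s_1$, which was arbitrary.

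Finally, constants and the scalar curvature of $g$ are bounded on each set $\{|x|\le X\}$. This gives the particular cases.
\end{pf}

\begin{rem}\rm
In this example the future of every point has infinite volume, so there is no volume singularity in the sense of [GH] either. The example is neither empty nor asymptotically flat, and it violates the strong energy condition. We do not know whether, in vacuum, a trapped surface forces a set of incomplete timelike geodesics having positive Liouville measure.
\end{rem}

\section{References}\label{sec.ref}

\bib{B} Bailleul I. {\it A probabilistic view on singularities.} J. Math. Phys. 52, 023520, 2011.

\bib{B-F} Bailleul I., Franchi J. {\it Nonexplosion criteria for relativistic diffusions.} Ann. Probab. 40, 2168-2196, 2012.

\bib{B-E-E} Beem J.K., Ehrlich P.E., Easley K.L. {\it Global Lorentzian geometry.} Second edition, Marcel Dekker, New York, 1996.

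\bib{Ca} Cabr\'e X. {\it Nondivergent elliptic equations on manifolds with nonnegative curvature.} Comm. Pure Appl. Math. 50, 623-665, 1997.

\bib{C-C} Caffarelli L.A., Cabr\'e X. {\it Fully nonlinear elliptic equations.} A.M.S. Colloquium Publications 43, Providence, 1995.

\bib{Ch} Christodoulou D. {\it The formation of black holes in general relativity.} European Mathematical Society, Z\"urich, 2009.

\bib{C-D-G-H} Chru\'sciel P.T., Delay E., Galloway G.J., Howard R. {\it Regularity of horizons and the area theorem.} Ann. Henri Poincar\'e 2, 109-178, 2001.

\bib{Du} Dudley R.M. {\it Lorentz-invariant Markov processes in relativistic phase space.} Arkiv f\"or Matematik 6, 241-268, 1965.

\bib{Et} Etherington I.M.H. {\it On the definition of distance in general relativity.} Phil. Mag. 15, 761-773, 1933.

\bib{F-LJ1} Franchi J., Le Jan Y. {\it Relativistic diffusions and Schwarzschild geometry.} Comm. Pure Appl. Math. 60, 187-251, 2007.

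\bib{F-LJ2} Franchi J., Le Jan Y. {\it Curvature diffusions in general relativity.} Comm. Math. Phys. 307, 351-382, 2011.

\bib{G-S} Galloway G.J., Senovilla J.M.M. {\it Singularity theorems based on trapped submanifolds of arbitrary co-dimension.} Class. Quantum Grav. 27, 152002, 2010.

\bib{GH} Garc\'{\i}a-Heveling L. {\it Volume singularities in general relativity.} Lett. Math. Phys. 114, 2024.

\bib{H-E} Hawking S.W., Ellis G.F.R. {\it The large scale structure of space-time.} Cambridge University Press, 1973.

\bib{H-P} Hawking S.W., Penrose R. {\it The singularities of gravitational collapse and cosmology.} Proc. Roy. Soc. London A 314, 529-548, 1970.

\bib{K} Kerr R.P. {\it Do black holes have singularities?} arXiv:2312.00841, 2023.

\bib{M-S} M\"uller O., S\'anchez M. {\it Lorentzian manifolds isometrically embeddable in $\mathbb L^N$.} Trans. Amer. Math. Soc. 363, 5367-5379, 2011.

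\bib{O} O'Neill B. {\it Semi-Riemannian geometry, with applications to relativity.} Academic Press, New York, 1983.

\bib{P} Penrose R. {\it Gravitational collapse and space-time singularities.} Phys. Rev. Lett. 14, 57-59, 1965.

\bib{S-G} Senovilla J.M.M., Garfinkle D. {\it The 1965 Penrose singularity theorem.} Class. Quantum Grav. 32, 124008, 2015.

\bigskip
\noindent\rule{\textwidth}{0.4pt}

\noindent\underline{A.M.S. Classification}: Primary 83C75, secondary 53C50, 83C57, 58J65.

\smallskip
\noindent\underline{Key Words}: Singularity theorems, Trapped surface, Timelike incompleteness, Null energy condition, Area theorem, Relativistic diffusions.

\noindent\rule{\textwidth}{0.4pt}

\end{document}
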